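\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\renewcommand\P{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\fn{\mathfrak n}
\newcommand\one{\mathbf 1}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\HH{HH}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\id{id}

\numberwithin{equation}{section}
\newtheorem{keythm}{Theorem}
\renewcommand\thekeythm{\Alph{keythm}}
\newtheorem{thm}[equation]{Theorem}
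\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{O'Grady's tenfolds, the Fano of lines, and a monad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kemboi and Segal identified the derived category of the Fano of lines in a cubic fourfold with the symmetric square of a non-commutative K3 surface. We prove that every projective hyperk\"ahler manifold of OG10 type, of non-maximal Picard number, is a fine moduli space of objects in a deformation of this category. This gives a modular description of all the 21-dimensional locally complete families of O'Grady's tenfolds.

The main step is to show that a certain monad on the Laza--Sacc\`a--Voisin tenfold deforms in every direction.
\end{abstract}

\maketitle

\section{Introduction}

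Fix a smooth cubic hypersurface $Y$ in $\P^5$, and write $F_Y$ for its variety of lines and $\cA_Y$ for its Kuznetsov component. One reason to care about the `non-commutative K3 surface' $\cA_Y$ is that it supplies a missing parameter. Polarized hyperk\"ahler manifolds of K3$^{[n]}$ type have 20 moduli, of which sheaves on K3 surfaces account for only 19. Moduli spaces of objects in $\cA_Y$ fill out infinitely many of the 20-dimensional families \cite{BLMNPS}.

For O'Grady's ten-dimensional deformation type the gap is wider. Here the polarized families have dimension 21. The original construction \cite{OG} has 19 parameters. The constructions from cubic 4-folds \cite{LSV, LPZ} and from bundles on hyperk\"ahler 4-folds \cite{Bo} have 20. None of these sources can do better, because their transcendental lattices have rank at most 22 and we need rank 23.

However, Kemboi and Segal \cite{KS} have proved Galkin's conjecture that
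\begin{equation}\label{galkin} D^b(F_Y)\cong \Sym^2\cA_Y, \end{equation}
and this category has 23 first-order deformations. That is more than either the variety $F_Y$ or the category $\cA_Y$ has. We will show that the extra deformations supply the parameter that O'Grady's tenfolds are missing.

Call a smooth and proper dg category $\cD$ over $\C$ a \emph{non-commutative K3$^{[2]}$} if its Serre functor is $[4]$ and it is deformation equivalent to \eqref{galkin}. The latter means that the two are linked by a finite chain of smooth and proper families over connected varieties. Say that a smooth projective variety $M$ is a \emph{fine moduli space of objects in $\cD$} if there is a Brauer class $\alpha$ and a functor $\Phi: D^b(M,\alpha)\to\cD$ such that the objects $E_m=\Phi(\cO_m)$ satisfy
\begin{equation}\label{fine}
\Ext^{<0}(E_m,E_{m'})=0,\qquad \dim\Hom(E_m,E_{m'})=\delta_{mm'},\qquad \Theta_m\xrightarrow{\ \sim\ }\Ext^1(E_m,E_m).
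\end{equation}
Here $\Theta_m=\Ext^1(\cO_m,\cO_m)$ is the tangent space. These conditions make the classifying map an open immersion of $M$ into the algebraic space of simple objects of $\cD$ \cite{TV}.

\begin{keythm}\label{A}
Let $M$ be a projective hyperk\"ahler manifold of OG10 type whose Picard number is not the maximal value 22. Then $M$ is a fine moduli space of objects in a non-commutative K3$^{[2]}$, and these objects satisfy $\Ext^2(E_m,E_m)=\wedge^2\Ext^1(E_m,E_m)$.

For any polarization $h$ on $M$, this description extends over an algebraic family that dominates the 21-dimensional moduli space of $(M,h)$.
\end{keythm}

As far as we know, this is the first modular description of any locally complete family of OG10 type. See \cite{BMS} for a survey of the programme of realizing hyperk\"ahler manifolds as moduli spaces. The theorem leaves out the countably many tenfolds of Picard number 22, and we do not construct stability conditions on $\cD$.

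The categories that appear are new.

\begin{cor}\label{new}
If $(M,h)$ is very general then $\cD$ is not defined over any field of transcendence degree less than 21. In particular it is not $\Sym^2\cA_Y$ for any cubic $Y$, and it is not the twisted derived category of any projective 4-fold of K3$^{[2]}$ type.
\end{cor}

Our strategy is to deform the moduli space first and to recover the category afterwards. Bottini \cite{Bo} has shown that, for general $Y$, the Laza--Sacc\`a--Voisin tenfold $J=J_Y$ is a moduli space of sheaves on $F_Y$. The universal sheaf gives a functor $\Phi: D^b(J,\alpha)\to D^b(F_Y)$. If $\Psi$ is its right adjoint then
$$T_0=\Psi\Phi$$
is a monad. Its kernel is a twisted complex on $J\times J$ of rank 27, the number of lines on a cubic surface.

\begin{keythm}\label{B}
For a general cubic $Y$ the monad $T_0$ is separable. It extends, as a separable monad, over a full neighbourhood of the origin in the 22-dimensional Kuranishi space of $J$.
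\end{keythm}

The terms are defined in Section \ref{BtoA}, where we also deduce Theorem \ref{A}. The category $\cD$ will consist of modules over the deformed monad.

The idea of deforming a category by deforming a monad on one of its moduli spaces is due to Markman and Mehrotra \cite{MM}, who treated K3 surfaces using hyperholomorphic sheaves. We use separability instead. It kills the obstructions, and it forces the category of modules to be smooth. To pass from a neighbourhood of $J$ to arbitrary tenfolds we use Verbitsky's idea \cite{Ve} of applying Ratner's theorems to the monodromy group.

\section{From B to A}\label{BtoA}

By a \emph{twist} on a complex manifold $M$ we mean a \v{C}ech 2-cocycle $\alpha$ with values in a finite group of roots of unity. This is a topological datum, so it makes sense on every small deformation of $M$. Twisted bundles have connections, Atiyah classes and real Chern characters in the usual way. Let
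$$\cK = D^b(M\times M,\,\alpha^{-1}\boxtimes\alpha)$$
be the triangulated category of kernels. We write convolution as juxtaposition, $\one=\cO_\Delta$ for its unit, $\circ$ for composition of morphisms, and $\Hom^i(E,F)$ for $\Hom(E,F[i])$.

A \emph{separable monad} is a kernel $T$ with morphisms $\mu:TT\to T$, $\eta:\one\to T$ and $e:\one\to TT$ such that
\begin{equation}\label{axioms}
\mu\circ\mu T=\mu\circ T\mu,\qquad \mu\circ\eta T=\id=\mu\circ T\eta,\qquad \mu\circ e=\eta,\qquad \mu T\circ Te=T\mu\circ eT.
\end{equation}
These are identities in the triangulated category, and we ask for no higher homotopies. The same definition makes sense for a smooth proper family, using perfect complexes on the fibre product.

Now suppose that $M$ is smooth and projective over a finitely generated $\C$-algebra $k$. Then $\Perf(M,\alpha)=\Perf R$ for a smooth and proper dg $k$-algebra $R$, and kernels are the same thing as perfect $R$-bimodules \cite{To}. We prove the following in Section \ref{modules}.

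\begin{prop}\label{category}
Any separable monad $T$ on $M$ comes from a map of dg $k$-algebras $R\to B$, unique up to quasi-isomorphism. The algebra $B$ is smooth and proper over $k$. For any $B$-bimodule $N$ the restriction map $\Hom_{B\text{-}B}(B,N)\to \Hom_{R\text{-}R}(R,N)$ is injective.
\end{prop}

So we obtain a smooth and proper category $\cD=\Perf B$, and a functor $\Phi=-\otimes_R B$ whose monad is $T$. By uniqueness this construction commutes with base change.

Let $\cM\to V$ be the Kuranishi family of $J=M_0$, where $V$ is a ball that we shrink as needed. Let $T$ be the monad given by Theorem \ref{B}. Whenever the fibre $M_t$ is projective the monad $T_t$ is algebraic by GAGA, so we get
$$\Phi_t: D^b(M_t,\alpha)\longrightarrow \cD_t.$$
At $t=0$ we recover Bottini's functor and $\cD_0=D^b(F_Y)$, because the image of that functor generates (Lemma \ref{split}). We claim (see Section \ref{families}) that all the $\cD_t$ are deformation equivalent. There are two further properties to check.

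\medskip
\emph{$M_t$ is a fine moduli space.} Let $C_t$ be the cone on $\eta:\one\to T_t$. It measures the failure of the maps
\begin{equation}\label{onext}\Phi_t:\Ext^i(\cO_m,\cO_{m'})\longrightarrow \Ext^i(E_m,E_{m'})\end{equation}
to be isomorphisms. At $t=0$ the $E_m$ are pairwise non-isomorphic stable sheaves, and for $m=m'$ the map \eqref{onext} is an isomorphism in degrees $i\le 2$ (Lemma \ref{extsheaves}). Hence at $t=0$ we have
\begin{equation}\label{amplitude}
\Hom^i(\cO_m, C_t(\cO_{m'}))=0\quad\text{if } i\le 0, \text{ or if } i=1 \text{ and } m=m'.
\end{equation}
Up to a shift these groups are the derived fibres of the perfect complex $C$. By semicontinuity and properness, \eqref{amplitude} therefore holds for all $t\in V$. This gives \eqref{fine}, and it also shows that $\wedge^2\Theta_m$ injects into $\Ext^2(E_m,E_m)$.

\medskip
\emph{$\cD_t$ has Serre functor $[4]$.} The Serre functors of $J$ and $F_Y$ are $[10]$ and $[4]$, so the right adjoint of $\Psi$ is $\Phi[-6]$. The counit of this adjunction is a morphism $\tau\in\Hom^6(T_0,\one)$. It is \emph{non-degenerate}, in the sense that $\tau\circ\mu$ exhibits $T_0[-6]$ as the right adjoint of $T_0$. In particular
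$$\Hom^i(T_0,\one)=\Hom^{i-6}(\one,T_0),$$
which is $\C$ for $i=6$ and zero for odd $i$ (Lemma \ref{extsheaves}). By cohomology and base change, $\tau$ extends over $V$ and spans $\Hom^6(T_t,\one)$ for every $t$. Non-degeneracy is an open condition, so it persists too.

Let $R\to B$ correspond to $T_t$. The Serre functor of $\cD_t$ is the dual bimodule $B^*$, and $\Hom^\bullet_{B\text{-}B}(B,B^*)$ is dual to Hochschild homology. The latter has constant dimension in smooth and proper families \cite{Mat}. So there is a non-zero bimodule map $\phi:B\to B^*[-4]$, because there is one for $\cD_0$. By Proposition \ref{category} it restricts to a non-zero element of
$$\Hom_{R\text{-}R}(R,B^*[-4])=\Hom_{R\text{-}R}(B,R^*[-4])=\Hom^6(T_t,\one),$$
and after scaling this element is $\tau$. Under the identification $B^*=\Hom_R(B,R)[10]$ the map $\phi$ is then $b\mapsto\tau(b\cdot-)$. This is a quasi-isomorphism by non-degeneracy.

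\medskip
Thus $\cD_t$ is a non-commutative K3$^{[2]}$. Since $\chi(E_m,E_m)=\operatorname{rank}T=27$, Serre duality gives $\dim\Ext^2(E_m,E_m)=45$, so this group equals $\wedge^2\Theta_m$.

We have now proved the first part of Theorem \ref{A} for the projective fibres over $V$. The second part follows for the same fibres. Indeed, Lemma \ref{algebraize} provides an algebraic family dominating the moduli space, and the conditions that we used are Zariski open on its base.

It remains to see that these fibres are all we need. We prove the following in Section \ref{ergodicity}.

\begin{prop}\label{ergodic}
Let $M$ be a projective manifold of OG10 type with Picard number at most 21. Then any non-empty Zariski open set of cubics contains a $Y$ such that $M$ occurs as a fibre over every neighbourhood of the origin in the Kuranishi space of $J_Y$.
\end{prop}

Together with Theorem \ref{B}, this proves Theorem \ref{A}.

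\begin{proof}[Proof of Corollary \ref{new}]
Suppose that $\cD$ is defined over an algebraically closed subfield $k\subset\C$. Then so is its space of simple objects, and so is each irreducible component of that space. Hence $M$ is birational to all of its conjugates under $\operatorname{Aut}(\C/k)$. By the Torelli theorem only countably many polarized hyperk\"ahler manifolds are birational to $M$. So the moduli point of $(M,h)$ has a countable orbit, which makes it a $k$-point. A very general moduli point has transcendence degree 21.

On the other hand, cubic 4-folds and polarized 4-folds of K3$^{[2]}$ type have 20 moduli, and Brauer groups do not change under extensions of algebraically closed subfields of $\C$.
\end{proof}

\begin{rem}
The hypothesis on the Picard number is used only in Proposition \ref{ergodic}. When it fails, the monodromy orbit of the period of $M$ is discrete.
\end{rem}

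\section{Supporting details}

\subsection{Hochschild cochains}\label{cochains}

Let $T$ be a separable monad and let $N$ be a $T$-bimodule in $\cK$, with actions $\lambda$ and $\rho$. For a morphism $f:T^n\to N$ we put
$$\delta f=\lambda\circ Tf+\sum_{i=1}^n(-1)^i f\circ T^{i-1}\mu T^{n-i}+(-1)^{n+1}\rho\circ fT.$$
We call $f:\one\to N$ \emph{central} if $\delta f=0$. For example, the last identity in \eqref{axioms} says that $e$ is central.

\begin{lem}\label{acyclic}
If $n\geq 1$ and $\delta f=0$ then $f=\delta(\kappa f)$, where $\kappa f=\lambda\circ Tf\circ eT^{n-1}$.
\end{lem}
\begin{proof}
This is the classical computation for separable algebras. It never permutes its variables, so it is valid in any additive monoidal category. In element notation, write $e=e_1\otimes e_2$. Then $(\kappa f)(a_1,\dots)=e_1f(e_2,a_1,\dots)$, and
$$(\kappa\delta f)(a_1,\dots,a_n)=e_1e_2\,f(a_1,\dots,a_n)-e_1f(e_2a_1,a_2,\dots)+e_1f(e_2,a_1a_2,\dots)-\cdots$$
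Since $e_1e_2=1$ and $e_1\otimes e_2a_1=a_1e_1\otimes e_2$, this is $f-\delta\kappa f$.
\end{proof}

\begin{rem}\label{modn}
Suppose that $\fn$ is an ideal of morphisms, for both composition and convolution, and that it has square zero. If $f\in\fn$ then the same proof works when the axioms hold only modulo $\fn$.
\end{rem}

\subsection{Categories of modules}\label{modules}

Separable algebras in a homotopy category automatically lift to the enhancement. For symmetric monoidal categories this is a result of Ramzi \cite{Ram}. We give the argument in our setting.

\begin{proof}[Proof of Proposition \ref{category}]
Represent $T$ by a cofibrant $R$-bimodule. Choose a chain map $m_2$ representing $\mu$ and a homotopy $m_3$ for its associativity. Suppose that $n\ge4$ and that we have $m_2,\dots,m_{n-1}$ satisfying the $A_\infty$ relations with fewer than $n$ inputs. The obstruction to finding $m_n$ is a $\delta$-closed element of $\Hom^{3-n}(T^n,T)$. Adding a chain map $c$ to $m_{n-1}$ changes it by $\pm\delta c$. So by Lemma \ref{acyclic} we can always continue, and $T$ becomes an $A_\infty$-algebra in $R$-bimodules.

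Given two such structures, we build an $A_\infty$-isomorphism with $f_1=\id$ in the same way. This time the obstructions are $\delta$-closed elements of $\Hom^{2-n}(T^n,T)$ for $n\geq 3$, and we remove them by changing $f_{n-1}$. The homotopy unit $\eta$ can be rectified in an essentially unique way \cite[Thm.~5.4.3.8]{HA}. A unital algebra in $R$-bimodules is the same as an algebra map $R\to B$, so we have existence and uniqueness.

The bar resolution of $B$ relative to $R$ gives a complete filtration on $\operatorname{RHom}_{B\text{-}B}(B,N)$. Its spectral sequence has $E_1^{p,q}=\Hom^q(T^p,N)$ and $d_1=\delta$. By Lemma \ref{acyclic} the next page is concentrated in the column $p=0$. So $\Hom_{B\text{-}B}(B,N)$ is exactly the set of central elements in $\Hom(\one,N)$, which proves the last claim.

In particular $e$ defines a bimodule map $B\to B\otimes_RB$ that splits the multiplication. Since $R$ is smooth, $B\otimes_RB$ is a perfect $B$-bimodule, and hence so is its summand $B$. Finally $B$ is proper because it is a perfect bimodule over the proper algebra $R$.
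\end{proof}

\subsection{Algebraic families}\label{families}

For a real class $\omega\in H^2(J,\R)$, let $V_\omega\subset V$ be the locus where it has type $(1,1)$. This is the zero set of the holomorphic function $t\mapsto(\sigma_t,\omega)$. Here $\sigma_t$ is the symplectic form and the pairing is the Beauville--Bogomolov form.

\begin{lem}\label{algebraize}
Let $h$ be an ample class on $M_t$. Near $t$, the restriction of $(\cM,h,\alpha,T)$ to $V_h$ is pulled back, along a holomorphic map, from an algebraic family over an irreducible affine variety $S$.
\end{lem}
\begin{proof}
Let $\cO$ be the analytic local ring of $V_h$ at $t$. The family is projective over this germ, so it comes from a smooth projective $\cO$-scheme. Since $\cO$ is henselian the twist is algebraic too. By Gabber's theorem it is represented by an Azumaya algebra, so twisted sheaves are modules over a coherent sheaf of algebras. Relative GAGA \cite{Ha} now shows that $(T,\mu,\eta,e)$ is algebraic over $\cO$. All these data, and the identities \eqref{axioms}, descend to a finitely generated subalgebra $k\subset\cO$. Take $S=\operatorname{Spec}k$.
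\end{proof}

The germ of $V_h$ is the Kuranishi space of $(M_t,h)$, so $S$ dominates the polarized moduli space. Proposition \ref{category} gives a smooth and proper family of categories over $S$. Therefore the deformation class of $\cD_t$ is locally constant on the part of $V_h$ where $h$ is ample.

\begin{lem}
The categories $\cD_t$, for $M_t$ projective, are all deformation equivalent.
\end{lem}
\begin{proof}
Consider the connected manifold of pairs $(t,\omega)$, where $\omega$ is a K\"ahler class on $M_t$. The pairs with $\omega$ rational are dense in it. So it is enough to show that the class of $\cD_t$ is constant on the rational pairs near any given point $(t_0,\omega_0)$.

Pick a second K\"ahler class $\omega_0'$ on $M_{t_0}$, not proportional to $\omega_0$. By local Torelli, $(\sigma_t,\omega_0)$ and $(\sigma_t,\omega_0')$ are the first two coordinates on a small polydisc around $t_0$. Let $\omega$ and $\omega'$ be close enough to $\omega_0$ and $\omega'_0$. Within this polydisc, $V_\omega$ and $V_{\omega'}$ are then graphs over two coordinate hyperplanes, so they are connected and they meet. Moreover $\omega$ is K\"ahler along the first and $\omega'$ is K\"ahler along the second.

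Fix a rational $\omega'$. Any two nearby rational pairs $(t_1,\omega_1)$ and $(t_2,\omega_2)$ are now linked by the chain $V_{\omega_1}, V_{\omega'}, V_{\omega_2}$.
\end{proof}

\subsection{Ergodicity}\label{ergodicity}

Here we prove Proposition \ref{ergodic}. The second cohomology of an OG10 manifold is the lattice
$$\Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus A_2(-1)$$
of signature $(3,21)$ \cite{Rap}, and its monodromy group is $O^+(\Lambda)$ \cite{On}. So the moduli space of marked manifolds has two components, exchanged by $-1$. We take all markings in one of them. Let $G$ be the identity component of $SO(\Lambda_\R)$, and let $\Gamma\subset G$ be the lattice of integral points. We view periods as oriented positive 2-planes in $\Lambda_\R$, and write $\Pi$ for the period of $M$.

\medskip
\emph{Choosing the cubic.} The N\'eron--Severi group of $J_Y$ contains a copy of $U$, and these manifolds vary in a 20-dimensional family \cite{LSV, Sa}. So their period map to the arithmetic quotient for $U^\perp$ is dominant. Hence our open set of cubics realizes all positive planes in $U^\perp_\R$ outside a nowhere dense analytic subset.

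By assumption $\Pi$ is not a rational plane. The classification of orbit closures \cite[Erratum]{Ve}, \cite{BL} leaves two cases.
\begin{itemize}
\item If $\Pi\cap\Lambda=0$ then the orbit $\Gamma\Pi$ is dense.
\item If $\Pi\cap\Lambda=\mathbb Z v$ then the closure of $\Gamma\Pi$ contains every positive plane through $v$.
\end{itemize}
In the second case we can move $v$ into $U^\perp$ by Eichler transvections \cite[Prop.~3.3]{GHS}. The positive planes in $U^\perp_\R$ through $v$ form a totally real submanifold of maximal dimension, and this cannot lie in a nowhere dense analytic subset. So in both cases the closure of $\Gamma\Pi$ contains the period of an admissible $J_Y$. Let $V$ be any neighbourhood of the origin in its Kuranishi space.

\medskip
\emph{Choosing the birational model.} So far we only know that some fibre over $V$ is birational to $M$. Fix a K\"ahler class $\omega$ on $M$ and consider the open set
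$$\Omega=\{g\in G\;:\; \text{for some } t\in V,\ g\Pi \text{ is the period of } M_t \text{ and } g\omega \text{ is K\"ahler on } M_t\}.$$
Let $H\cong SO(1,21)^\circ$ be the identity component of the pointwise stabilizer of $\Pi$. It acts transitively on the rays in the positive cone of $M$, so $\Gamma H$ meets $\Omega$. We will find $\gamma\in\Gamma$ and $u\in H$ such that $\gamma u\in\Omega$ and $u\omega$ is still K\"ahler on $M$. Then $\gamma$ is a parallel transport operator that preserves the Hodge structure and takes a K\"ahler class to a K\"ahler class. By the global Torelli theorem \cite[Thm.~1.3]{Ma} this gives $M\cong M_t$.

A class in the positive cone of $M$ is K\"ahler if it is positive on all rational curves \cite{Bou}. This holds whenever its orthogonal projection to $\NS(M)_\R$ is ample. The complement of $\NS(M)_\R$ in $\Pi^\perp$ is negative definite and non-zero. So the isotropic vectors $\xi\in\Pi^\perp$ with ample projection form a non-empty open subset of the light cone. Take such a $\xi$, and a vector $a\in\Pi^\perp\cap\xi^\perp$ with $(a,a)<0$. They give a nilpotent element
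$$n: x\mapsto (x,\xi)a-(x,a)\xi$$
of $\operatorname{Lie}H$. Put $u_s=\exp(sn)$. As $s\to\infty$ the ray through $u_s\omega$ tends to the ray through $\xi$. Hence $u_s\omega$ is K\"ahler for all $s\gg 0$.

By Ratner's theorems \cite{Rat}, the forward orbit $\{\Gamma u_s\}$ equidistributes in a closed orbit $\Gamma L\subset\Gamma\backslash G$. Here $L$ is a connected subgroup that contains the $u_s$, and it belongs to a countable list depending only on $\Gamma$. Our elements $n$ form an open subset of an adjoint orbit of $H$. This orbit is a connected analytic manifold that spans $\operatorname{Lie}H$, so no open subset of it lies in a countable union of proper subspaces. We can therefore choose $n$ so that $L\supset H$. Then $\Gamma L$ meets $\Omega$, and so $\Gamma u_s$ meets $\Omega$ for arbitrarily large $s$. This completes the proof. \qed

\section{The proof of Theorem B}

We first compute the groups that control deformations of $T_0$. Then we deform it to all orders (Proposition \ref{formal}), and finally we deal with convergence. Throughout we write $X=F_Y$.

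\subsection{Bottini's moduli space}

The lines in a smooth hyperplane section of $Y$ form a smooth Lagrangian surface $\Sigma\subset X$. Its Betti numbers are $1,10,45,10,1$, and the cup product $\wedge^2H^1(\Sigma,\C)\to H^2(\Sigma,\C)$ is an isomorphism \cite[Ch.~5, 6]{Hu}. In particular $\chi(\cO_\Sigma,\cO_\Sigma)=27$.

\begin{thm}\cite[Thm.~1.1]{Bo}
For $Y$ in a non-empty Zariski open set, the sheaves $\cO_\Sigma$ lie in a smooth connected component $J$ of the moduli scheme of semistable sheaves on $X$. This component is isomorphic to the Laza--Sacc\`a--Voisin tenfold.
\end{thm}

The points of $J$ are torsion-free sheaves of rank one on integral surfaces \cite{Bo}, so they are stable. Let $\cU$ be a twisted universal sheaf on $J\times X$, the kernel of $\Phi$. The derived fibres of $T_0[-10]$ are the complexes $\operatorname{RHom}(E_m,E_{m'})$, so $T_0$ has rank 27. We also have
$$\Hom^i(\one,T_0)=\Ext^i(\cU,\cU).$$
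Write $\cE^q$ for the relative Ext sheaves of $(\cU,\cU)$ over $J$, and $\Theta$ for the tangent bundle of $J$.

\begin{lem}\label{extsheaves}
The sheaves $\cE^0,\dots,\cE^4$ are $\cO,\,\Theta,\,\wedge^2\Theta,\,\Theta^\vee,\,\cO$, where the middle isomorphism is the Yoneda product. The groups $\Ext^i(\cU,\cU)$ vanish for odd $i$. They have dimension $1$ for $i=0$ and dimension $24$ for $i=2$.
\end{lem}
\begin{proof}
The first statement is essentially in \cite{Bo}, but there is a short argument. By stability, smoothness, Serre duality and $\chi=27$, the groups $\Ext^q(E_m,E_m)$ have dimensions $1,10,45,10,1$ for every $m$. So the $\cE^q$ are vector bundles, and only $\cE^2$ needs to be identified.

At the point $\cO_\Sigma$ we have the multiplicative spectral sequence
$$H^p(\Sigma,\Omega^q_\Sigma)\Longrightarrow\Ext^{p+q}(\cO_\Sigma,\cO_\Sigma),$$
which degenerates for dimension reasons. So $\wedge^2\Theta\to\cE^2$ is an isomorphism at this point. Both bundles are self-dual. The determinant of the map is therefore a non-zero section of a numerically trivial line bundle, and it vanishes nowhere.

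Now use $H^p(J,\cE^q)\Rightarrow\Ext^{p+q}(\cU,\cU)$ and $\Theta\cong\Omega^1_J$. Since $J$ has no odd cohomology \cite{dCRS}, all terms with $p+q$ odd are zero. In degree 2 we get $1+22+1$.
\end{proof}

We still have to choose the twist. On the diagonal, $T_0[-10]$ has cohomology sheaves $\cE^q$, and these have $c_1=0$. So $c_1(T_0)=p_1^*\ell-p_2^*\ell$ for some $\ell\in\NS(J)_\Q$. A root of a line bundle on $J$ is a twisted line bundle, and we are free to tensor $\cU$ by it. This changes the cocycle $\alpha$ but not its Brauer class. Since the rank of $T_0$ is non-zero, we can and do arrange that
\begin{equation}\label{c1}c_1(T_0)=0.\end{equation}

\subsection{Separability}

Let $K=\Phi\Psi$, viewed as a kernel on $X\times X$, and let $\varepsilon:K\to\one_X$ be the counit. The right adjoint of $\Psi$ is $\Phi[-6]$, and the kernel of $\Psi$ is $\cU^\vee[4]$. So
\begin{equation}\label{shift6}\Hom^i(\one_X,K)=\Hom^{i+6}(\Psi,\Psi)\cong\Ext^{i+6}(\cU,\cU).\end{equation}

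\begin{lem}\label{split}
The counit $\varepsilon$ has a section $s:\one_X\to K$. In particular the image of $\Phi$ generates $D^b(X)$ up to direct summands.
\end{lem}
\begin{proof}
Let $\bar\sigma$ span $H^2(J,\cO)$, and let $s$ correspond to $\bar\sigma^3\cdot\id_\Psi$ under \eqref{shift6}. Then $\varepsilon\circ s$ is a scalar $c$, and we must show that $c\neq0$.

Evaluate on a skyscraper sheaf $\cO_x$. Choose a basis $\xi_1,\dots,\xi_4$ of $\Ext^1(\cO_x,\cO_x)$, and let $\theta\in\Ext^4(\cO_x,\cO_x)$ be its product. Our two adjunctions are related by Serre duality, so the Serre traces satisfy
$$c\cdot\tr_X(\theta)=\tr_J\big(\bar\sigma^3\cdot\Psi(\theta)\big).$$
Multiplication by $\bar\sigma^3$ is an isomorphism $H^4(J,\cO)\to H^{10}(J,\cO)$. So we need $\Psi(\xi_1)\cdots\Psi(\xi_4)$ to have non-zero trace in $H^4(J,\cO)$.

The $\Psi(\xi_i)$ are Kodaira--Spencer classes, and so they are components of the Atiyah class of $\cU^\vee$; compare \cite{KM}. Up to a non-zero constant, our trace is therefore the value on $\xi_1\wedge\dots\wedge\xi_4$ of the K\"unneth component of $\ch_4(\cU)$ in
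$$H^{0,4}(J)\otimes H^{4,0}(X).$$
Since $\ch_4(\cU)$ is real, this component is conjugate to the one in $H^{4,0}(J)\otimes H^{0,4}(X)$. By the same reasoning, that one is the 4-form on $J$ given by the Yoneda product $\wedge^4\Theta\to\cE^4$. This product is non-zero, because $\wedge^2\Theta=\cE^2$ and the Serre pairing on $\cE^2$ is perfect. Finally, a non-zero holomorphic 4-form on $X$ vanishes nowhere.
\end{proof}

For any kernel $N$ on $X\times X$, the kernel $\Psi N\Phi$ is a $T_0$-bimodule.

\begin{lem}\label{centre}
The central elements of $\Hom^i(\one,\Psi N\Phi)$ form a copy of $\Hom^i(\one_X,N)$.
\end{lem}
\begin{proof}
By adjunction $\Hom^i(T_0^n,\Psi N\Phi)=\Hom^i(K^{n+1},N)$. In these terms an element $z\in\Hom^i(K,N)$ is central when $z\circ\varepsilon K=z\circ K\varepsilon$. This holds if $z=u\circ\varepsilon$. Conversely, composing the equation with $sK$ gives $z=(z\circ s)\circ\varepsilon$. The map $u\mapsto u\circ\varepsilon$ is injective because $\varepsilon$ is split.
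\end{proof}

Taking $N=K$, the section $s$ gives a central element $e:\one\to T_0T_0$ with $\mu\circ e=\eta$. So $T_0$ is separable. We also obtain the two facts that drive the deformation theory.

\begin{lem}\label{key}\leavevmode
\begin{enumerate}
\item The only central element of $\Hom^1(\one,T_0T_0)$ is zero.
\item Let $o\in\Hom^2(T_0,T_0)$. If $\delta o=0$, and the trace of $o$ in $H^2(J\times J,\cO)$ is zero, then $o=0$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{centre} and \eqref{shift6}, the central elements in (1) form a copy of $\Ext^7(\cU,\cU)$, which is zero.

For (2), Lemma \ref{acyclic} tells us that $o$ is in the image of
$$\delta:\Hom^2(\one,T_0)\longrightarrow\Hom^2(T_0,T_0).$$
The source has dimension 24. By Lemma \ref{centre} with $N=\one_X$, the kernel is $\HH^2(X)$, which has dimension $1+21+1=23$. So the image is a line. It contains
$$\delta(\bar\sigma\cdot\eta)=\pm(p_1^*\bar\sigma-p_2^*\bar\sigma)\cdot\id,$$
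whose trace is $\pm27(p_1^*\bar\sigma-p_2^*\bar\sigma)\neq0$. Hence the trace is injective on this line.
\end{proof}

\begin{rem}
The count in (2) is the identity $b_2(\mathrm{OG10})=b_2(\mathrm{K3}^{[2]})+1$. It says that, apart from changing the gerbe, $D^b(J,\alpha)$ has exactly the same first-order deformations as $D^b(F_Y)$.
\end{rem}

\subsection{Formal deformations}

Let $A'\to A$ be a surjection of local Artin $\C$-algebras with one-dimensional kernel. Fix a deformation of $J$ over $A'$, and let $\cK_{A'}$ and $\cK_A$ be the categories of relative kernels. A subscript $0$ denotes restriction to $J\times J$. We use the standard deformation theory of perfect complexes (see \emph{e.g.} \cite{HT}) in the following form.
\begin{enumerate}
\item[(a)] An object $E\in\cK_A$ lifts if and only if a class $o(E)\in\Hom^2(E_0,E_0)$ vanishes. This class is natural for morphisms in $\cK_A$, and $o(EF)=o(E)F_0+E_0o(F)$. The group $\Hom^1(E_0,E_0)$ acts transitively on the lifts, with the same Leibniz rule.
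\item[(b)] Given lifts of $E$ and $F$, a morphism $f:E\to F$ lifts if and only if a class $\partial f\in\Hom^1(E_0,F_0)$ vanishes. The operation $\partial$ obeys the Leibniz rule for composition and for convolution. Changing the lifts by $b_E$ and $b_F$ changes $\partial f$ by $b_F\circ f_0-f_0\circ b_E$.
\item[(c)] The morphisms in $\cK_{A'}$ that vanish over $A$ form an ideal $\fn$ of square zero.
\end{enumerate}
To see the compatibility with convolution, write $A'$ as a homotopy fibre product $A\times_{\C\oplus\C[1]}\C$. The monoidal $\infty$-categories of kernels form the corresponding fibre product \cite[\S16.2]{SAG}. Then $o$ and $\partial$ record first-order deformations over $\C\oplus\C[1]$, and these obey the Leibniz rule.

\begin{prop}\label{formal}
Let $(T,\mu,\eta,e)$ be a separable monad over $A$ that deforms $T_0$. Then it lifts to a separable monad over $A'$.
\end{prop}
\begin{proof}
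We first lift the data, and then correct them so that the axioms hold.

\emph{The kernel.} Naturality of $o$ with respect to $\mu$ says that
$$o(T)\circ\mu_0=\mu_0\circ\big(o(T)T_0+T_0o(T)\big),$$
or in other words that $\delta o(T)=0$. Suppose that $\alpha^r=1$, so the tensor power $T^{\otimes r}$ is untwisted. By \eqref{c1} its determinant is trivial on $J\times J$, and hence also over $A$ since $H^1(\cO)=0$. The obstruction to lifting this determinant is $r\cdot27^{r-1}\tr o(T)$, so $\tr o(T)=0$. By Lemma \ref{key}(2) we have $o(T)=0$. Choose a lift $T'$.

\emph{The morphisms.} Applying $\partial$ to the associativity of $\mu$ gives $\delta(\partial\mu)=0$. So $\partial\mu=\delta b$ for some $b\in\Hom^1(T_0,T_0)$, by Lemma \ref{acyclic}. Changing $T'$ by $b$ changes $\partial\mu$ by $-\delta b$. After this change $\mu$ has a lift $\mu'$.

Now that $\partial\mu=0$, applying $\partial$ to the centrality of $e$ shows that $\partial e$ is central. It vanishes by Lemma \ref{key}(1), so $e$ has a lift $e'$. The unit has a lift $\eta'$ because $\Hom^1(\one,T_0)=0$. The axioms \eqref{axioms} now hold modulo $\fn$.

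\emph{Associativity.} The associator $a=\mu'\circ\mu'T'-\mu'\circ T'\mu'$ lies in $\fn$, and like any associator it satisfies $\delta a=0$. By Remark \ref{modn} we have $a=\delta c$ with $c\in\fn$. The associator of $\mu'+c$ is $a-\delta c=0$, so we replace $\mu'$ by $\mu'+c$.

\emph{The unit.} Left multiplication by $\eta'$ is $\id+\nu$ for some $\nu\in\fn$. Replace $\eta'$ by $2\eta'-\mu'\circ(\eta'\eta')$. Left multiplication becomes $2(\id+\nu)-(\id+\nu)^2=\id$, and the same happens on the right.

\emph{Separability.} The morphism $\delta e':T'\to T'T'$ lies in $\fn$ and is $\delta$-closed. So it equals $\delta w$ for some $w\in\fn$, and after subtracting $w$ we may assume that $e'$ is central. Then $\mu'\circ e'=\eta'+z$, where $z\in\fn$ is central. Multiply $e'$ on the left by $\eta'-z$. The result is still central, and its product is $\eta'$.
\end{proof}

Let $\hat V$ be the formal completion of $V$ at the origin. By induction we obtain a compatible system $\hat T$ of separable monads over the infinitesimal neighbourhoods of the origin.

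\subsection{Convergence}

We finish by applying Artin's approximation theorem. For this we must reduce to finitely many equations in finitely many unknowns.

\begin{lem}\label{kuranishi}
After shrinking $V$, there is a polydisc $W$, a holomorphic family of kernels $\mathbb T$ over $V\times W$, and a formal map $\hat y:\hat V\to W$ with $\hat y(0)=0$, such that $\hat T$ is the pull-back of $\mathbb T$ along the graph of $\hat y$.
\end{lem}
\begin{proof}
This is Kuranishi's construction, applied to the description of perfect complexes by flat antiholomorphic superconnections \cite{Bl, BSW}. The twist is locally constant, so it has no effect on the analysis.

Represent $T_0$ by a bounded complex $E$ of twisted vector bundles, with total Dolbeault differential $D_0$. We can identify the Dolbeault algebras of the fibres $M_t\times M_t$ with a fixed graded algebra, whose differential $\bar\partial_t$ is holomorphic in $t$. A connection on $E$ extends $D_0$ to a holomorphic family $D_t$ of $\bar\partial_t$-superconnections. The deformations of $T_0$ are then the solutions, up to gauge, of
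$$(D_t+a)^2=0,\qquad a\in\bigoplus_p A^{0,p}\big(\mathcal End^{1-p}E\big).$$
Choose metrics, and impose the equations $D_0^*a=0$ and $D_0^*(D_t+a)^2=0$. By Hodge theory and the implicit function theorem, they have a unique small solution $a(t,x)$ with given harmonic part $x\in\Hom^1(T_0,T_0)$. This solution is holomorphic in $(t,x)$. By the Bianchi identity it is flat exactly when the harmonic part of its curvature vanishes. Call this harmonic part $q(t,x)\in\Hom^2(T_0,T_0)$.

After a formal gauge transformation, $\hat T$ is given by a formal solution $\hat x(t)$ of $q=0$. P\l oski's form of Artin approximation \cite{Pl} says that $\hat x(t)=x(t,\hat y(t))$, where $x(t,y)$ is convergent and $q(t,x(t,y))\equiv0$. We let $\mathbb T$ be the family defined by $a(t,x(t,y))$.
\end{proof}

For $0\le i,j\le3$ consider the relative $\operatorname{RHom}(\mathbb T^i,\mathbb T^j)$. By Grauert's theorem it is represented near the origin of $V\times W$ by a bounded complex $L_{ij}$ of finite free modules, compatibly with base change. Since these complexes are free, composition and convolution are represented by bilinear chain maps between them.

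A separable monad structure on the pull-back of $\mathbb T$ along a map $y:V\to W$ is therefore given by:
\begin{itemize}
\item cocycles $\mu$, $\eta$ and $e$ in the degree $0$ terms of the pull-backs of $L_{21}$, $L_{01}$ and $L_{02}$; and
\item for each identity in \eqref{axioms}, an element of degree $-1$ that bounds the difference of its two sides.
\end{itemize}
Together with $y$, these are finitely many unknown functions of $t$, subject to finitely many analytic equations.

The monad $\hat T$ gives a formal solution. Indeed, modulo each power of the maximal ideal the $L_{ij}$ become finite-dimensional complexes, so taking cohomology commutes with the inverse limit. By Artin's theorem \cite{Ar} there is a convergent solution with the same value at $t=0$. This is a separable monad over a neighbourhood of the origin in $V$, and it extends $T_0$. Theorem \ref{B} is proved. \qed

\end{document}
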